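\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mT}{\mathcal{T}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The classification of real $\vee$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
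We classify the irreducible real $\vee$-systems of every rank $d\ge3$, and with them the real polyhedral K\"ahler (PK) arrangements. In rank three the Schreiber--Veselov catalog is complete, so the maximal number of vectors is $31$. In higher rank the list consists of the previously known systems and a one-parameter family of $15$ vectors in $\R^4$. All the associated arrangements are restrictions of Coxeter arrangements, which proves the freeness conjecture of Feigin and Veselov in the real case. The main step shows that, with three exceptions, the arrangement is crystallographic. This follows from periodicity of the monodromy of the Dubrovin connection in its parameter, combined with WKB asymptotics.
\end{abstract}

\maketitle

\section{Introduction}

A finite set $\mA$ of covectors defines a function $\sum_{\alpha\in\mA}\alpha(x)^2\log\alpha(x)^2$. Veselov \cite{V} found the conditions under which this function solves the generalized WDVV equations, and called the resulting configurations $\vee$-systems. Examples include Coxeter root systems, their restrictions \cite{FV1}, and several deformations \cite{CV,FV2}. In rank two there is no condition, so the classification problem begins in rank three. The known examples of that rank were cataloged by Schreiber and Veselov \cite{SV}.

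De Borbon, Panov and Veselov \cite{BPV} identified irreducible real $\vee$-systems with real PK arrangements. They proved that these arrangements are simplicial and that the catalog is complete up to $27$ vectors. De Borbon and Veselov \cite{BV} then proved infinitesimal projective rigidity, and finiteness of the number of projective classes in each rank $d\ge 3$. Panov \cite{P} showed that an irreducible system of rank three has at most $186$ vectors. Completeness of the catalog, and the classification in higher rank, remained open.

In this paper we solve both problems. The bounds in \cite{BV,P} come from counting intersection points. We study instead how the monodromy of the Dubrovin connection depends on its parameter $\kappa$. For rational weights, rigidity makes this dependence periodic. The arrangement, which is visible at $\kappa=0$, can therefore be computed in the limit $\kappa\to+\infty$. In this limit the wall-crossing coefficients are sums of Stokes multipliers $2\cos(\pi/m)$, and this gives an integrality property.

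\subsection{Main results}

We consider $\vee$-systems up to linear isomorphisms and sign changes of the vectors. We write $(W,J)$ for the restriction of the Coxeter system $W$ to the fixed space of a parabolic subgroup of type $J$. Our first result is structural.

\begin{theorem}\label{thm:cryst}
Let $\mA$ be an irreducible real $\vee$-system of rank $d\ge3$. Then either its arrangement $\Delta_\mA$ is crystallographic, or $\mA$ is one of $H_3$, $(H_4,A_1)$, $H_4$.
\end{theorem}

Crystallographic arrangements were classified by Cuntz and Heckenberger \cite{CH3,CH}. In rank three this leads to the following.

\begin{theorem}\label{thm:three}
Every irreducible real $\vee$-system of rank three belongs to the Schreiber--Veselov catalog. In particular it has at most $19$ vectors, unless it is the system $(H_4,A_1)$ with $31$ vectors.
\end{theorem}

Next, we treat the remaining ranks.

\begin{theorem}\label{thm:higher}
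The irreducible real $\vee$-systems of rank $d\ge4$ are the following.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item $\mathfrak A_d(c)=\{\sqrt{c_ic_j}\,(e_i-e_j):0\le i<j\le d\}$, with all $c_i>0$.
\item $\mathfrak B_d(c)$, consisting of $\sqrt{c_ic_j}\,(e_i\pm e_j)$ for $1\le i<j\le d$ and $\sqrt{2c_i(c_i+c_0)}\,e_i$ for $1\le i\le d$. Here $c_i>0$ and $c_i+c_0\ge0$ for $i\ge1$, and zero vectors are omitted.
\item $F_4(t)$, $t>0$: the positive roots of $F_4$, with the short ones multiplied by $t$.
\item $AB_4(t)$, $1<t<3$: with indices in $\{1,2,3\}$ and $i<j$, the vectors
\[
e_1\pm e_2\pm e_3\pm e_4,\qquad \sqrt{2t+2}\;e_k,\qquad \sqrt{t-1}\,(e_i\pm e_j),\qquad \sqrt{6/t-2}\;e_4 .
\]
\item $W_4(t)$, $\frac12<t<2$: with indices in $\{1,2,3\}$ and $i<j$, the $15$ vectors
\[
e_k+f_l,\qquad \sqrt{\tfrac{2t-1}{3}}\,(e_i-e_j),\qquad \sqrt{\tfrac{2-t}{3t}}\,(f_i-f_j).
\]
Here the $e_k$ and the $f_l$ span complementary planes, and $\sum e_k=\sum f_l=0$.
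\item $H_4$, $E_6$, $E_7$, $E_8$, and the restrictions $(E_r,J)$ of rank at least four.
\end{enumerate}
\end{theorem}

The items overlap. The family $W_4(t)$ deforms $W_4(1)=(E_6,A_2)$, and we have not found it in the literature. The other systems are known \cite{CV,FV1,FV2}.

Feigin and Veselov \cite{FV3} observed that all known real $\vee$-arrangements are Coxeter restrictions, and conjectured that $\vee$-arrangements are always free.

\begin{corollary}\label{cor:free}
Every real PK arrangement of rank $d\ge3$ is linearly equivalent to a Coxeter arrangement or a restriction of one. The arrangement of every real $\vee$-system is hereditarily free.
\end{corollary}

The proof of Theorem~\ref{thm:cryst} uses no computer calculation. Theorems~\ref{thm:three} and~\ref{thm:higher} also rely on earlier computer-assisted results, quoted in Theorems~\ref{thm:known} and~\ref{thm:CH}. Complex $\vee$-systems are not treated here.

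\subsection{Outline of the paper}

Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:periodic} deduces periodicity of the monodromy from the rigidity argument of \cite{BV}. The connections involved are Dunkl connections in the sense of \cite{CHL}. Section~\ref{sec:walls} defines the wall-crossing coefficients and reduces them to rank two.

Section~\ref{sec:tree} is the analytic part. It attaches a metric tree to each multiple plane and computes the coefficients for large $\kappa$. The turning point analysis is classical \cite{O,S}. Comparing recessive solutions by WKB is familiar from \cite{GMN}.

Section~\ref{sec:roots} turns the asymptotics into exact relations. At $\kappa=0$ these are the frieze relations of polygon dissections \cite{HJ}. Sections~\ref{sec:three}--\ref{sec:weights} prove the main theorems. A reduction to the crystallographic classification was used earlier, for supersolvable simplicial arrangements, in \cite{CM}.

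\section{$\vee$-systems and crystallographic arrangements}\label{sec:background}

\subsection{Euclidean $\vee$-systems}

Let $\mA=\{\alpha_1,\dots,\alpha_n\}\subset\R^d$ consist of pairwise non-proportional vectors. Write $\alpha_j=\sqrt{w_j}\,u_j$ with $|u_j|=1$, and put $P_j=u_ju_j^\top$ and $\Delta_\mA=\{u_j^\perp\}$. The $w_j$ are the \emph{weights}. We extend the inner product bilinearly to $\C^d$.

A \emph{plane} of $\mA$ is a subspace $\Pi$ spanned by two of its vectors. It is \emph{double} if it contains exactly two of them and \emph{multiple} otherwise. We write $j\in\Pi$ for $u_j\in\Pi$, and $i\sim j$ if $u_i,u_j$ span a double plane. Let $P_\Pi$ be the orthogonal projection to $\Pi$, and put $A_\Pi=\sum_{j\in\Pi}w_jP_j$.

\begin{definition}
The set $\mA$ is a \emph{Euclidean $\vee$-system} if $\sum_jw_jP_j=\Id$, if $A_\Pi=\nu_\Pi P_\Pi$ with $\nu_\Pi\in\R$ for each multiple plane, and if $(u_i,u_j)=0$ whenever $i\sim j$.
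\end{definition}

A real $\vee$-system is a spanning set of covectors which is Euclidean for its \emph{canonical form} $\sum\alpha(x)^2$. The definition gives $[P_j,A_\Pi]=0$ for $j\in\Pi$. Grouping the vectors by the planes through $u_j$, we get
\begin{equation}\label{eq:group}
w_j+\sum_{\Pi\ni j}(\nu_\Pi-w_j)=1,\qquad
|v|^2=\sum_{\Pi\ni j}\nu_\Pi|P_\Pi v|^2+\sum_{i\sim j}w_i(v,u_i)^2\quad(v\perp u_j),
\end{equation}
where $\Pi$ runs over multiple planes.

The system is irreducible exactly when it has no partition into two mutually orthogonal parts. In that case only scalars commute with all the $P_j$. If also $d\ge3$, every multiple plane lies in an irreducible subsystem of rank three: adjoin a vector not orthogonal to it.

An irreducible subsystem $\mA\cap W$ is a Euclidean $\vee$-system in its span after scaling. The \emph{restriction} to an intersection $X$ of hyperplanes is a Euclidean $\vee$-system too \cite{FV1,FV2}. It is obtained by projecting to $X$ and adding the weights of proportional vectors. We will often use that three distinct $P_j$ in one plane are linearly independent.

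\begin{theorem}[{\cite[Theorems 1.1, 1.2, 1.6, Corollary 3.8, Lemma 11.2]{BPV}}]\label{thm:BPV}
Let $\mA$ be an irreducible Euclidean $\vee$-system.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\Delta_\mA$ is simplicial. Two walls of a chamber meet at a right angle if their normals span a double plane, and at an acute angle otherwise.
\item The weight vectors of the $\vee$-systems with arrangement linearly equivalent to $\Delta_\mA$ are the PK weights of $\Delta_\mA$. They form a convex open subset of an affine space defined over $\Q$. Each of them determines its $\vee$-system up to equivalence.
\end{enumerate}
\end{theorem}

We call $\mA$ \emph{isolated} if the set in (ii) is a point.

\begin{theorem}[{\cite[Theorem 1.7, Proposition 12.3, Tables 1 and 2]{BPV}}]\label{thm:known}
The catalog \cite{SV} contains all irreducible rank-three real $\vee$-systems with at most $27$ vectors. Exactly $17$ arrangements in the catalog \cite{CEL} of simplicial line arrangements admit PK weights. One is $A(31,1)$, the arrangement of $(H_4,A_1)$, and the others have at most $19$ lines. The non-isolated ones are
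\[
A(6,1),\ A(7,1),\ A(8,1),\ A(9,1),\ A(10,2),\ A(11,1),\ A(13,1),\ A(13,2).
\]
The systems $(E_6,A_1^3)$ and $(E_7,A_1^2A_2)$ are isolated, and so is $(E_8,J)$ for $J=A_1A_4$, $A_1^2A_3$, $A_2A_3$, $A_1A_2^2$.
\end{theorem}

\subsection{Crystallographic arrangements}

A simplicial arrangement is \emph{crystallographic} \cite{C} if one can choose normals $\pm\rho$ to its hyperplanes so that, for each chamber, every chosen normal is an integer combination of those of its walls.

\begin{theorem}[\cite{CH3,CH,C,CL}]\label{thm:CH}
Every irreducible crystallographic arrangement of rank three occurs in the catalog \cite{CEL}. Every one of rank at least four is a Weyl arrangement or a restriction of one.
\end{theorem}

\subsection{Chambers and their graphs}

\emph{Until the end of Section~\ref{sec:higher}, $\mA$ is an irreducible Euclidean $\vee$-system of rank $d\ge3$ with rational weights.} By Theorem~\ref{thm:BPV}(ii), rationality does not restrict $\Delta_\mA$.

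Label the walls of one chamber by $1,\dots,d$. Transport the labels to adjacent chambers so that the common facet keeps its label, and walls cutting it in the same face have the same label. This is consistent, because $S^{d-1}$ is simply connected and an even number of chambers surrounds each face of codimension two.

Let $u_{C,a}$ be the inward unit normal to the wall $a$ of $C$, and write $w_a$ for its weight. For a set $I$ of labels, the \emph{$I$-residue} of $C$ consists of the chambers reached from $C$ by crossing walls with labels in $I$. They correspond to the chambers of the subsystem spanned by the $u_{C,a}$, $a\in I$.

The \emph{graph} of $C$ joins $a$ and $b$ if $(u_{C,a},u_{C,b})\ne0$. It is connected. Otherwise its components would split $\R^d$ into orthogonal subspaces. Crossing a wall keeps each normal in its subspace, so $\mA$ would be reducible.

\section{Rigidity and periodicity}\label{sec:periodic}

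Flat sections of the Dubrovin connection are the $\C^d$-valued solutions of
\begin{equation}\label{eq:conn}
d\psi=\kappa\sum_jw_jP_j\psi\;d\log(u_j,x).
\end{equation}
The system is integrable for every $\kappa\in\C$. In this section we show that its residues are rigid, and deduce that its monodromy is periodic in $\kappa$. Throughout,
\[
q^x=e^{i\pi\kappa x},\qquad [x]=\sin(\pi\kappa x).
\]

\subsection{Rigidity of the residues}

The first lemma and its proof are due to de Borbon and Veselov \cite{BV}. We repeat the argument to make clear that only the planes of $\mA$ are involved.

\begin{lemma}\label{lem:proj}
Let $x_j\in\C^d$ be close to $u_j$. Suppose that for each multiple plane $\Pi$ the vectors $x_j$, $j\in\Pi$, span a plane. Then there is $g$ close to $\Id$ with $x_j\in\C gu_j$ for all $j$.
\end{lemma}

\begin{proof}
It suffices to show that, at $([u_j])$, the variety of such configurations in $(\CP^{d-1})^n$ has the same Zariski tangent space as the $\GL_d$-orbit. The linearized equations are real. A real solution is a family $v_j\perp u_j$ with $v_j-P_\Pi v_j=E_\Pi u_j$ for $j\in\Pi$, where $E_\Pi:\Pi\to\Pi^\perp$ is linear. Take it orthogonal to the orbit for the form $\sum w_j|v_j|^2$. This means that $\sum w_jv_ju_j^\top=0$.

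Put $M_\Pi=\sum_{j\in\Pi}w_j(P_\Pi v_j)u_j^\top$. For a multiple plane,
\[
\sum_{j\in\Pi}w_jv_ju_j^\top=M_\Pi+\nu_\Pi E_\Pi,\qquad
\nu_\Pi|E_\Pi|^2=\sum_{j\in\Pi}w_j\bigl(|v_j|^2-|P_\Pi v_j|^2\bigr).
\]
Expand $|\sum w_jv_ju_j^\top|^2$ over the multiple planes and use \eqref{eq:group}:
\begin{align*}
0&=\sum_jw_j^2|v_j|^2+\sum_\Pi\Bigl(|M_\Pi|^2+\nu_\Pi^2|E_\Pi|^2-\sum_{j\in\Pi}w_j^2|v_j|^2\Bigr)\\
&=\sum_\Pi|M_\Pi|^2+\sum_j\sum_{i\sim j}w_iw_j(v_j,u_i)^2 .
\end{align*}
Hence $M_\Pi=0$ for every plane, and $P_\Pi v_j=0$ for double planes $\Pi\ni j$.

For an irreducible configuration of rank three, the conditions $v_j\perp u_j$ and $M_\Pi=0$ for all planes force all $v_j=0$ \cite[Proposition 6.6]{BV}. Apply this to the projections of the $v_j$ to each irreducible rank-three subsystem. We get $P_\Pi v_j=0$ for the multiple planes $\Pi\ni j$ as well, so $v_j=0$.
\end{proof}

\begin{lemma}\label{lem:residues}
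Let $B_j$ be complex idempotents of rank one close to $P_j$, and put $B_\Pi=\sum_{j\in\Pi}w_jB_j$. If $[B_j,B_\Pi]=0$ whenever $j\in\Pi$, then $(B_j)$ is conjugate to $(P_j)$.
\end{lemma}

\begin{proof}
Write $B_j=x_jy_j^\top$. For a multiple plane, each $x_j$, $j\in\Pi$, is an eigenvector of $B_\Pi$ with eigenvalue near $\nu_\Pi$. So these vectors span a plane, and likewise the $y_j$. By Lemma~\ref{lem:proj}, after conjugation $B_j=gP_j/(gu_j,u_j)$ with $g$ near $\Id$.

The sum $\sum w_jB_j$ commutes with every $B_i$ and has trace $d$, so it equals $\Id$. Thus
\[
g^{-1}=\sum_jw_jP_j/(gu_j,u_j).
\]
The linearization at $\Id$ is the real equation $\dot g=\sum w_j(\dot gu_j,u_j)P_j$. For a real solution,
\[
\sum w_j|\dot gu_j|^2=|\dot g|^2=\sum w_j(\dot gu_j,u_j)^2 .
\]
So every $u_j$ is an eigenvector of the symmetric matrix $\dot g$, which is therefore scalar. Since scalars solve the nonlinear equation, they are its only solutions near $\Id$.
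\end{proof}

\subsection{Periodicity}

Choose meridians $\ell_j$ generating the fundamental group of the complexified complement of $\Delta_\mA$. Let $R_j(\kappa)$ be their monodromy matrices for \eqref{eq:conn}.

\begin{proposition}\label{prop:periodic}
Let $F$ be meromorphic on $\C$. Suppose that for small $\kappa\ne0$ it is given by a rational function of the $R_j(\kappa)$ whose value is unchanged under simultaneous conjugation. Then $F$ has a positive integer period.
\end{proposition}

\begin{proof}
Choose a positive integer $N$ with all $Nw_j\in\Z$ and put $s=q^{2/N}$. For small $\kappa$,
\begin{equation}\label{eq:R}
R_j=\Id+(s^{Nw_j}-1)B_j,
\end{equation}
where $B_j(\kappa)$ is an idempotent of rank one, holomorphic in $\kappa$, with $B_j(0)=P_j$. Let $Y$ be the Zariski closure of the set of points $(s,(gB_j(\kappa)g^{-1})_j)$ with $\kappa$ small and $g\in\GL_d(\C)$, taken in the space where $s\neq0$. It is irreducible.

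Near a generic point of $\Pi^\perp$, the local fundamental group is generated by conjugates of the $\ell_j$, $j\in\Pi$, whose product is central in that group. Write the matrix commutator of such a generator with this product in terms of \eqref{eq:R}. It has the form
\[
(s-1)^2\bigl(N^2w_j[B_j,B_\Pi]+(s-1)Z\bigr),
\]
where $Z$ is polynomial in $s^{\pm1}$ and the $B_i$. The second factor vanishes on $Y$. By Lemma~\ref{lem:residues}, near $(1,(P_j))$ the set $Y\cap\{s=1\}$ lies in one orbit, of dimension $d^2-1$. Hence $\dim Y\le d^2$.

Generic orbits in $Y$ have dimension $d^2-1$, and $s$ and $F$ are constant on them. So $F$ is algebraic over $\C(s)$. The meromorphic functions $F(\kappa+lN)$, $l\in\Z$, are then roots of one polynomial over $\C(s)$, and two of them coincide.
\end{proof}

\section{Wall-crossing}\label{sec:walls}

We attach a basis of solutions of \eqref{eq:conn} to each chamber and compare the bases of adjacent chambers.

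We use the standard normal form \cite{YT}. An integrable system with logarithmic poles along coordinate hyperplanes $z_i=0$, and with small residues $\Lambda_i$, has a fundamental solution $H(z)\prod z_i^{\Lambda_i}$. Here $H$ is holomorphic, also in parameters, and $H(0)=\Id$.

Let $\kappa$ be small. Near the open facet $a$ of $C$ there is a solution of the form $(u_{C,a},x)^{\kappa w_a}\phi(x)$, with $\phi$ holomorphic and non-zero. Substitution in \eqref{eq:conn} shows that on the facet $\phi$ is a multiple of $u_{C,a}$, and determines this multiple up to a constant. We can therefore normalize the solution by
\begin{equation}\label{eq:norm}
\psi_{C,a}(x)=\bigl(u_{C,a}+o(1)\bigr)\prod_j|(u_j,x)|^{\kappa w_j(u_j,u_{C,a})^2}
\end{equation}
as $x$ approaches the facet. At $\kappa=0$ we have $\psi_{C,a}=u_{C,a}$. So the $\psi_{C,a}$ form a basis of solutions on $C$.

Let $C'$ be the chamber across the wall $a$. Let $T$ denote continuation from $C$ to $C'$ along a small half-circle on which $\arg(u_{C,a},x)$ decreases by $\pi$. Then
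\begin{equation}\label{eq:crossa}
\psi_{C',a}=-q^{w_a}\,T\psi_{C,a}.
\end{equation}

The same definitions apply to the \emph{planar system} of a plane $\Pi$. This is \eqref{eq:conn} with $x$ and $\psi$ in $\Pi\otimes\C$ and the sum taken over $j\in\Pi$. It reduces to an ordinary Fuchsian system. By the Frobenius method its solutions \eqref{eq:norm} extend meromorphically to all $\kappa$, without poles for $\kappa\ge0$.

\begin{lemma}\label{lem:reduce}
Let $b\ne a$, and let $\Pi$ be spanned by $u_{C,a}$ and $u_{C,b}$. For small $\kappa$,
\begin{equation}\label{eq:crossb}
\psi_{C',b}=T\bigl(\lambda\,\psi_{C,b}+\mu\,\psi_{C,a}\bigr).
\end{equation}
Each of $\lambda,\mu$ is the corresponding coefficient for the planar system times a factor $e^{\epsilon\kappa}$ with $\epsilon\in\R$. The monodromy near a generic point of $\Pi^\perp$ is the sum of the planar monodromy and a trivial representation.
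\end{lemma}

\begin{proof}
Take $x_0$ in the open face of $C$ common to the walls $a,b$, and put $x=x_0+\delta y$ with $y\in\Pi\otimes\C$. In the coordinates $(\delta,y)$ the system has a logarithmic pole along $\delta=0$, with residue $\kappa A_\Pi$. By the normal form,
\[
\psi\longmapsto\lim_{\delta\to0^+}\delta^{-\kappa A_\Pi}\psi(x_0+\delta y)
\]
is an isomorphism onto the sum of the planar solutions and the constants in $\Pi^\perp\otimes\C$. It commutes with continuation in $y$.

Apply the normal form at the crossing of $\delta=0$ with $(u,y)=0$, where $u=u_{C,a}$. It shows that this limit commutes with taking the leading term \eqref{eq:norm}. The eigenvalue of $A_\Pi$ on $u$ is $\sum_{j\in\Pi}w_j(u_j,u)^2$. So $\psi_{C,a}$ goes to the normalized planar solution times
\[
\prod_{j\notin\Pi}|(u_j,x_0)|^{\kappa w_j(u_j,u)^2}.
\]
The same holds for $\psi_{C,b}$ and $\psi_{C',b}$. As the planar solutions form a two-dimensional space, the lemma follows.
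\end{proof}

Thus $\lambda$ and $\mu$ are meromorphic on $\C$. For a double plane the planar system is diagonal, so $\lambda=e^{\epsilon\kappa}$ and $\mu=0$. For a multiple plane, $u_{C',b}=\lambda(0)u_{C,b}+\mu(0)u_{C,a}$ gives $\lambda(0),\mu(0)>0$.

\section{The tree of a multiple plane}\label{sec:tree}

Fix a plane $\Pi$ containing $k\ge3$ vectors. We show that periodicity forces the turning points of the planar system to lie on a tree. We then compute $\lambda$ and $\mu$ for large $\kappa$ by walking along this tree. In this section sums and products run over $j\in\Pi$.

\subsection{The reduced system}

Identify $\Pi$ with $\R^2$ and write $u_j=(\cos\theta_j,\sin\theta_j)$ and $z_j=e^{2i\theta_j}$. The $\vee$-condition says that $\sum w_jz_j=0$. Use the coordinates $x_\pm=x_1\pm ix_2$ for both $x$ and $\psi$, and put
\[
z=-x_+/x_-,\qquad \psi=h\Psi,\qquad h=\prod(u_j,x)^{\kappa w_j/2}.
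\]
Then $(u_j,x)$ is a constant multiple of $x_-(z-z_j)$, and $2P_j=\left(\begin{smallmatrix}1&z_j\\ \bar z_j&1\end{smallmatrix}\right)$. The planar system becomes
\begin{equation}\label{eq:reduced}
\frac{d\Psi}{dz}=\kappa\Phi\Psi,\qquad
\Phi=\begin{pmatrix}0&f\\ g&0\end{pmatrix},\qquad
f=\frac12\sum\frac{w_jz_j}{z-z_j},\qquad g=\frac12\sum\frac{w_j\bar z_j}{z-z_j}.
\end{equation}
It is regular at $\infty$ and has exponents $\pm\kappa w_j/2$ at $z_j$. Pairs of opposite sectors of $\Pi$ correspond to the arcs into which the $z_j$ cut the unit circle.

We have $2zg=\sum w_j/(z-z_j)$. By the Gauss--Lucas argument, all $k-2$ zeros of $g\,dz$ lie in the open unit disc. The zeros of $f\,dz$ are their reflections in the circle. Put
\[
\varphi=fg\,dz^2 .
\]
At each zero of $\varphi$ the matrix $\Phi\,dz$ is thus nilpotent and \emph{non-zero}. Along the arcs $g\,dz=\overline{f\,dz}$, so $\varphi>0$ there.

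\begin{lemma}\label{lem:beta}
There are an integer $M>0$ and a rational function $\beta$ such that
\[
\beta(z)=\pm\cosh\Bigl(M\int_v^z\sqrt\varphi\Bigr)\quad\text{for every zero $v$ of $\varphi$.}
\]
\end{lemma}

\begin{proof}
The traces of the monodromy of \eqref{eq:reduced} are entire in $\kappa$. They are periodic by Lemma~\ref{lem:reduce} and Proposition~\ref{prop:periodic}. Finitely many traces generate all of them, so they have a common period $M$. We take $M$ with all $Mw_j/2\in\Z$.

The monodromy is irreducible for small $\kappa\ne0$, hence outside a countable set. For generic $\kappa$ we can therefore choose fundamental matrices $\Psi_\kappa,\Psi_{\kappa+M}$ with equal monodromy. Then $S_\kappa=\Psi_{\kappa+M}\Psi_\kappa^{-1}$ is single-valued; it is a Schlesinger transformation. Comparing exponents, its only singularities are poles of order at most $Mw_j/2$ at the $z_j$. It satisfies
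\begin{equation}\label{eq:S}
S_\kappa'=\kappa[\Phi,S_\kappa]+M\Phi S_\kappa .
\end{equation}
The $S_\kappa$ lie in a fixed finite-dimensional space. Scale them to norm one and take a limit $S\ne0$ along a sequence $\kappa\to\infty$. By \eqref{eq:S}, $[\Phi,S]=0$.

Let $E_\pm$ be the local eigenprojections of $\Phi$, so that $S=b_+E_++b_-E_-$. Multiply \eqref{eq:S} by $E_\pm$ and take traces. The commutator drops out, and $\tr(E_\pm'S)=0$. In the limit we get
\[
db_\pm=\pm M\sqrt\varphi\;b_\pm .
\]
At a zero $v$ of $\varphi$, the matrix $S(v)$ commutes with a non-zero nilpotent matrix, so it has a single eigenvalue $b(v)$. Hence $b_\pm=b(v)\exp(\pm M\int_v\sqrt\varphi)$, and $b(v)\neq0$ because $S\ne0$. In particular $\det S=b(v)^2$ is constant. Scale $S$ so that $\det S=1$, and put $\beta=\frac12\tr S$.
\end{proof}

\subsection{The tree}

Let $\Gamma=\beta^{-1}([-1,1])$, with length element $\frac2\pi|\sqrt\varphi|$. Let $\mT_\Pi$ be its part in the closed unit disc. We call $v\in\mT_\Pi$ a \emph{node} if its valence $m_v$ is at least three.

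\begin{lemma}\label{lem:tree}
The graph $\mT_\Pi$ is a tree with one leaf on each of the $k$ arcs and no other leaves. Its nodes are the zeros of $\varphi$ in the disc, and $\varphi$ has order $m_v-2$ at $v$. The path between the two leaves next to $z_j$ has length $w_j$. It cuts off a \emph{face} of the disc, which a primitive $\xi$ of $\sqrt\varphi$ maps onto the half-strip
\[
\re\xi\ge0,\qquad 0\le\im\xi\le\pi w_j/2 .
\]
These $k$ faces tile the disc. All edge lengths lie in $\frac1M\Z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:beta}, $\Gamma$ contains every zero $v$ of $\varphi$ and is given by $\re\int_v\sqrt\varphi=0$. So it is symmetric in the circle, has valence $m$ at a zero of order $m-2$, and is smooth elsewhere.

The poles of $\beta$ are the $z_j$, and its finite critical values lie in $\{\pm1\}$. Each component of $\CP^1\setminus\Gamma$ is therefore a disc containing exactly one $z_j$. The residue of $\sqrt\varphi$ there is $\pm w_j/2$. So $\xi$ identifies the punctured component with the half-cylinder $\{\re\xi>0\}/i\pi w_j\Z$.

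Along an arc $\sqrt\varphi$ is real and non-zero, with infinite integral at both ends. So the arc crosses $\Gamma$ exactly once. The two half-arcs ending at $z_j$ are horizontal rays, and they cut the half-cylinder into two half-strips exchanged by the reflection. This gives the faces.

Their vertical sides join consecutive leaves and cover $\mT_\Pi$, so $\mT_\Pi$ is connected. It has no cycle, since every face reaches the circle. Finally $\beta=\pm1$ at the zeros of $\varphi$, so paths in $\Gamma$ between zeros have length in $\frac2M\Z$. An edge ending at a leaf is half of such a path.
\end{proof}

Up to isometry, $\mT_\Pi$ depends only on $\mA\cap\Pi$. For example, if $k=3$ it is a tripod, and each weight is the sum of the lengths of two legs.

Let $C,C',a,b,\Pi$ be as in Lemma~\ref{lem:reduce}, with $\Pi$ multiple. The chambers $C,C'$ determine consecutive leaves of $\mT_\Pi$. For a node $v$ on the path between them, let $x_v\in(0,w_a)$ be its distance from the leaf of $C$. Define
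\begin{equation}\label{eq:p}
p^C_{ab}(q)=\sum_v\gamma_v\,q^{x_v},\qquad \gamma_v=2\cos(\pi/m_v)\in[1,2),
\end{equation}
where $v$ runs over these nodes. The sum is not empty. For a double plane put $p^C_{ab}=0$.

\subsection{Asymptotics of the wall-crossing coefficients}

\begin{proposition}\label{prop:wkb}
For a multiple plane there are real constants $\epsilon,\epsilon'$ and constants $\omega,\omega'$ of modulus one such that, as $\kappa\to+\infty$,
\[
\lambda=\omega e^{\epsilon\kappa}\bigl(1+o(1)\bigr),\qquad
\mu=\omega'e^{\epsilon'\kappa}\bigl(p^C_{ab}(q)+o(1)\bigr).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:reduce} we may work with the planar system. Choose the orientation of $\Pi$ so that the half-circle defining $T$ projects into the disc. Let $U$ be the face at $z_a$, with coordinate $\xi$. Since $z-z_a\sim\mathrm{const}\cdot e^{-2\xi/w_a}$, its lower side belongs to $C$ and its upper side to $C'$. The nodes on its boundary are at $\xi_v=i\pi x_v/2$.

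\emph{Step 1: recessive solutions.} Put $r=(f/g)^{1/4}$ and $y=\Psi_+/r$. With primes denoting $d/d\xi$, the system \eqref{eq:reduced} is equivalent to
\begin{equation}\label{eq:schr}
y''=(\kappa^2+V)y,\qquad V=r\,(1/r)''.
\end{equation}
The potential decays exponentially as $\re\xi\to\infty$. Near a node of valence $m$, the function $1/r$ is $(\xi-\xi_v)^{1/2-1/m}$ times a non-vanishing holomorphic function of $(\xi-\xi_v)^{2/m}$. Hence
\begin{equation}\label{eq:V}
V=\bigl(m^{-2}-\tfrac14+o(1)\bigr)(\xi-\xi_v)^{-2}.
\end{equation}
Let $y_U$ be the solution asymptotic to $e^{-\kappa\xi}$ at infinity in $U$. The function $\eta=e^{\kappa\xi}y_U$ satisfies
\[
\eta(\xi)=1+\int_0^\infty\frac{1-e^{-2\kappa s}}{2\kappa}\,V(\xi+s)\,\eta(\xi+s)\,ds .
\]
Let $\delta(\xi)$ be the distance to the nearest $\xi_v$. Iteration and \eqref{eq:V} give, on the closed face minus the nodes,
\begin{equation}\label{eq:jost}
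|e^{\kappa\xi}y_U-1|\le\exp\Bigl(\frac{\mathrm{const}}{\kappa\,\delta(\xi)}\Bigr)-1 .
\end{equation}

Let $e_0,\dots,e_l$ be the edges on the vertical side of $U$, from bottom to top. Continue $\xi$ and $r$ across $e_i$ to the neighbouring face, where $\re\xi\le0$. Let $y_i$ be the solution asymptotic to $e^{\kappa\xi}$ at infinity in that face, continued back to $U$. It satisfies the analogue of \eqref{eq:jost} in its own face.

\emph{Step 2: passing a node.} Let $v$ lie between $e_{i-1}$ and $e_i$, and put $m=m_v$ and $\zeta=\kappa(\xi-\xi_v)$. By \eqref{eq:V}, equation \eqref{eq:schr} converges, locally uniformly on the Riemann surface of $\log\zeta$, to
\[
d^2y/d\zeta^2=\bigl(1+(m^{-2}-\tfrac14)\zeta^{-2}\bigr)y .
\]
Its only solution asymptotic to $e^{-\zeta}$ as $\zeta\to+\infty$ is $\mathsf k(\zeta)=\sqrt{2\zeta/\pi}\,K_{1/m}(\zeta)$, where $K_\nu$ is the modified Bessel function. By \eqref{eq:jost} and Montel's theorem,
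\[
e^{\kappa\xi_v}y_U\to\mathsf k(\zeta),\qquad
e^{-\kappa\xi_v}y_{i-1}\to\mathsf k(e^{i\pi}\zeta),\qquad
e^{-\kappa\xi_v}y_i\to\mathsf k(e^{-i\pi}\zeta).
\]
Each limit holds first in the respective face, and then everywhere by continuous dependence of solutions on the equation.

The identity $K_\nu(e^{i\pi}\zeta)+K_\nu(e^{-i\pi}\zeta)=2\cos(\pi\nu)K_\nu(\zeta)$ reads
\[
\mathsf k(e^{-i\pi}\zeta)=\mathsf k(e^{i\pi}\zeta)-\sqrt{-1}\,\gamma_v\,\mathsf k(\zeta).
\]
The two functions on the right are linearly independent. So the coefficients expressing $y_i$ through $y_{i-1}$ and $y_U$ converge after the above scaling. Since $e^{2\kappa\xi_v}=q^{x_v}$, summing over the nodes gives
\begin{equation}\label{eq:stokes}
y_l=(1+o(1))\,y_0-\sqrt{-1}\,\bigl(p^C_{ab}(q)+o(1)\bigr)\,y_U .
\end{equation}

\emph{Step 3: normalization.} Write $\doteq$ for equality up to a factor $\omega e^{\epsilon\kappa}$, with constants $|\omega|=1$ and $\epsilon\in\R$. Take $h>0$ on $C$. Its continuation to $C'$ is $q^{-w_a/2}|h|$.

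The solutions $\psi_{C,a}$, $\psi_{C,b}$ and $\psi_{C',b}$ are recessive in $U$, across $e_0$, and across $e_l$, respectively. On the arc of $C$ the coordinate $\xi$ is real. By \eqref{eq:norm}, the functions $y$ of $\psi_{C,a}$ and $\psi_{C,b}$ are therefore $\doteq y_U$ and $\doteq y_0$. On the arc of $C'$ we have $e^{\kappa\xi}=q^{w_a/2}e^{\kappa\re\xi}$, and this phase matches that of $1/h$. So the function $y$ of $T^{-1}\psi_{C',b}$ is $\doteq y_l$. Now \eqref{eq:stokes} proves the proposition.
\end{proof}

\section{Roots and Gram matrices}\label{sec:roots}

We now combine periodicity with the asymptotics. This gives exact wall-crossing rules, and shows that a single chamber determines the whole system. Fix one integer $M$ that works for all multiple planes.

\subsection{Exact wall-crossing}

\begin{proposition}\label{prop:exact}
For each small real $\kappa$ there are non-zero multiples $\rho^\kappa_{C,a}$ of the $\psi_{C,a}$ such that, whenever $C'$ is the chamber across the wall $a$ of $C$,
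\begin{equation}\label{eq:exact}
\rho^\kappa_{C',a}=-q^{w_a}T\rho^\kappa_{C,a},\qquad
\rho^\kappa_{C',b}=T\bigl(\rho^\kappa_{C,b}+p^C_{ab}(q)\rho^\kappa_{C,a}\bigr)\quad(b\ne a).
\end{equation}
For $\kappa=0$ they can be chosen as inward normals $\rho_{C,a}$, and then
\begin{equation}\label{eq:roots}
\rho_{C',a}=-\rho_{C,a},\qquad \rho_{C',b}=\rho_{C,b}+p^C_{ab}(1)\,\rho_{C,a}.
\end{equation}
\end{proposition}

\begin{proof}
List the coefficients in \eqref{eq:crossa} and \eqref{eq:crossb} for all $C,a,b$, omitting $\mu$ for double planes. For small $\kappa$ they form a point $\mathbf t(\kappa)$ of an algebraic torus. Let $\mathbf t^\infty(\kappa)$ be the point formed by the corresponding coefficients in \eqref{eq:exact}. Rescaling the $\psi_{C,a}$ multiplies $\mathbf t$ by an arbitrary element of a certain subtorus. So it suffices to prove $\chi(\mathbf t)=\chi(\mathbf t^\infty)$ for each character $\chi$ trivial on this subtorus.

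Identify the solutions on each chamber with the fibre at a base point, along some path. Each $T$ becomes a monodromy matrix. For small $\kappa\neq0$ the line $\C\psi_{C,a}$ becomes the image of $R-\Id$, where $R$ is the monodromy of a meridian. We may compute $\chi(\mathbf t)$ from any generators of these lines, for instance from the vectors $(R-\Id)v$ with $v$ generic. Hence Proposition~\ref{prop:periodic} applies to the meromorphic function $\chi(\mathbf t)$.

Let $\Lambda$ be a common period of $\chi(\mathbf t)$ and $\mathbf t^\infty$. By Proposition~\ref{prop:wkb}, for generic real $\kappa$ and integers $l\to+\infty$,
\[
\chi(\mathbf t(\kappa))=\chi(\mathbf t(\kappa+l\Lambda))
=\omega e^{\epsilon(\kappa+l\Lambda)}\bigl(\chi(\mathbf t^\infty(\kappa))+o(1)\bigr),
\]
with $|\omega|=1$ and $\epsilon$ real. Thus $\epsilon=0$ and $\chi(\mathbf t)=\omega\chi(\mathbf t^\infty)$ identically.

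At $\kappa=0$, corresponding coordinates of $\mathbf t$ and $\mathbf t^\infty$ are real and have the same sign. So $\omega=1$. For the same reason, at $\kappa=0$ the rescaling factors can be replaced by their absolute values.
\end{proof}

\subsection{Gram matrices}

The $P_j$ are symmetric. So the inner product of a solution for $-\kappa$ with a solution for $\kappa$ is constant, and is preserved by $T$. For small real $\kappa\ne0$ put
\[
G^C_{ab}=(\rho^{-\kappa}_{C,a},\rho^\kappa_{C,b}),\qquad L^C_{ab}=-G^C_{ab}/G^C_{aa}\quad(a\ne b).
\]
The diagonal entries are non-zero because $\psi_{C,a}\to u_{C,a}$ as $\kappa\to0$. We drop $C$ from the notation, and use a prime for the chamber across the wall $a$.

\begin{proposition}\label{prop:gram}
The matrix $G$ is symmetric. With the notation of \eqref{eq:p},
\begin{equation}\label{eq:L}
L_{ab}=\sum_v\gamma_v\frac{[w_a-x_v]}{[w_a]},\qquad L'_{ab}=\sum_v\gamma_v\frac{[x_v]}{[w_a]} .
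\end{equation}
For $b,c\ne a$, with $b=c$ allowed,
\begin{equation}\label{eq:G}
G'_{aa}=G_{aa},\qquad G'_{ab}=-L'_{ab}G_{aa},\qquad
G'_{bc}=G_{bc}+(L'_{ab}L'_{ac}-L_{ab}L_{ac})\,G_{aa}.
\end{equation}
As $\kappa\to0$, the product $L_{ab}L_{ba}$ tends to $\cos^2\theta_{ab}$, where $\theta_{ab}$ is the dihedral angle.
\end{proposition}

\begin{proof}
From \eqref{eq:exact} we get $G'_{aa}=G_{aa}$ and $p_{ab}=L_{ab}+q^{w_a}L'_{ab}$. Exchanging the chambers gives $p'_{ab}=L'_{ab}+q^{w_a}L_{ab}$, where $p'_{ab}=\sum\gamma_vq^{w_a-x_v}$. Solving these two equations gives \eqref{eq:L}.

So $L_{ab}$ is even in $\kappa$. As $G_{ba}(\kappa)=G_{ab}(-\kappa)$, the matrix $G$ is symmetric. The expression $G_{bc}-G_{ba}G_{ac}/G_{aa}$ is unchanged by \eqref{eq:exact}, which gives \eqref{eq:G}. Finally, $L_{ab}L_{ba}$ is unchanged by rescaling, so it can be computed from the $\psi_{C,a}$. These tend to the unit normals.
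\end{proof}

Divide all the matrices by one diagonal entry of one of them. Since the graph of a chamber is connected, all entries then become rational functions of $q^{1/M}$ with real coefficients. We regard them as such, and put $\F=\Q(q^{1/M})$.

\begin{lemma}\label{lem:series}
Expand a non-zero $L_{ab}$ in increasing powers of $q$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The non-zero coefficients are the numbers $\pm\gamma_v$, and the first is positive. In particular, all coefficients have absolute value less than $2$.
\item $L_{ab}$ determines $w_a$, $p_{ab}$ and $L'_{ab}$.
\item The matrix $G$ of one chamber, up to a factor, determines the weighted arrangement up to linear equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:L},
\[
L_{ab}=\sum_v\gamma_v\,(q^{x_v}-q^{2w_a-x_v})\,(1+q^{2w_a}+q^{4w_a}+\cdots),
\]
and the $x_v\in(0,w_a)$ are distinct. This proves (i). The terms before the first negative one form $p_{ab}$. The exponent of the last of them and that of the first negative term have mean $w_a$. This proves (ii). For (iii), apply (ii), \eqref{eq:G} and \eqref{eq:roots} from chamber to chamber.
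\end{proof}

\subsection{A criterion for integrality}

Let $I$ be a connected set of labels in the graph of $C$. We say that $C$ is \emph{balanced on $I$} if there are $\sigma_a\in\{1,\sqrt2\}$ with $L_{ab}\in(\sigma_a/\sigma_b)\F$ for all distinct $a,b\in I$. By Lemma~\ref{lem:series}(i), this means that all nodes occurring in $p_{ab}$ have valence $3$ if $\sigma_a=\sigma_b$, and valence $4$ otherwise. If $I$ contains all labels we say simply that $C$ is \emph{balanced}.

\begin{lemma}\label{lem:balanced}
If $C$ is balanced on $I$, then so is every chamber of its $I$-residue, with the same $\sigma_a$. If some chamber is balanced, then $\Delta_\mA$ is crystallographic.
\end{lemma}

\begin{proof}
Since $I$ is connected, the hypothesis says that $(\sigma_a\sigma_bG_{ab})_{a,b\in I}$ is a multiple of a matrix over $\F$. The same $\gamma_v$ occur in $L_{ab}$ and $L'_{ab}$, so \eqref{eq:G} preserves this property.

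If $I$ contains all labels, every number $p^C_{ab}(1)\sigma_b/\sigma_a$ is an integer. By \eqref{eq:roots}, the bases $(\sigma_a\rho_{C,a})_a$ of all chambers generate one lattice. Their members are primitive in it, so each hyperplane receives exactly one pair of opposite normals. These normals have the crystallographic property.
\end{proof}

\section{$\vee$-systems of rank three, Theorem~\ref{thm:three}}\label{sec:three}

Let $d=3$. We find a chamber whose vertices have small multiplicities, and determine its Gram matrix when it is not balanced.

If $k_1,k_2,k_3$ are the multiplicities of the vertices of a chamber, Euler's formula on $S^2$ gives
\[
\sum_C\Bigl(\frac1{k_1}+\frac1{k_2}+\frac1{k_3}-1\Bigr)=4 .
\]
At most one $k_i$ equals $2$, since graphs are connected. So some chamber $C$ has multiplicities $(2,3,k)$ with $3\le k\le5$. Name its walls so that the vertex $ac$ is double, $bc$ is triple, and $ab$ has multiplicity $k$. Let $\mT$ be the tree of $ab$.

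\begin{lemma}\label{lem:cases}
Either $C$ is balanced, or $\mT$ has a single node, of valence $5$.
\end{lemma}

\begin{proof}
We have $\sum(m_v-2)=k-2\le3$. If all nodes have valence $3$, take all $\sigma$ equal to $1$. If there is a single node of valence $4$, take $\sigma_a=\sqrt2$ and $\sigma_b=\sigma_c=1$.

It remains to exclude two nodes of valences $4$ and $3$. The first would carry three consecutive leaves. A chamber belonging to the middle leaf is balanced on $\{a,b\}$ with $\sigma_a\ne\sigma_b$. By Lemma~\ref{lem:balanced} all nodes of $\mT$ then have valence $4$, a contradiction.
\end{proof}

\subsection{A node of valence five}

Assume that $\mT$ has a single node of valence $5$. Put $\tau=2\cos(\pi/5)$, so that $\tau^2=\tau+1$. We will use the identities
\[
[x]^2-[y]^2=[x+y][x-y],\qquad [1+x]-[1-x]=[2][x]/[1].
\]
Number the chambers $C_j$ around the vertex $ab$ cyclically, with $C_1=C$. Let $h_j$ be the wall between $C_j$ and $C_{j+1}$, so that $h_0,h_1$ are the walls $a,b$ of $C$.

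\begin{lemma}\label{lem:legs}
The five legs of $\mT$ have equal length.
\end{lemma}

\begin{proof}
Let $d_j$ be the length of the leg of $C_j$, and let $N_j$ be the diagonal Gram entry of $h_j$. The wall $h_j$ has weight $d_j+d_{j+1}$. Symmetry of the Gram matrix of $C_{j+1}$ gives
\[
N_j\frac{[d_j]}{[d_j+d_{j+1}]}=N_{j+1}\frac{[d_{j+2}]}{[d_{j+1}+d_{j+2}]} .
\]
So up to a common factor $N_j=X_j+X_{j+1}$, where $X_j=\cot(\pi\kappa d_j)$. Crossing $h_j$, formula \eqref{eq:G} gives $N_{j+1}-N_{j-1}=\tau^2(X_{j+1}-X_j)$. That is,
\[
X_{j+2}-X_{j-1}=\tau\,(X_{j+1}-X_j).
\]
All the $X_j$ lie in $\sqrt{-1}\,\F$ and $\tau$ is irrational. Hence $X_{j+1}=X_j$.
\end{proof}

Rescale $\kappa$ and the unit of length so that these legs have length $1$. Each $h_j$ then has weight $2$. We normalize $N_j=1$, and the $L$-entries between consecutive $h_j$ equal $\tau[1]/[2]$. Let $x,2-x,z$ be the legs of the tripod of $bc$. Here $x$ belongs to $C$, and $w_c=x+z$.

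\begin{lemma}\label{lem:x}
We have $x=1$.
\end{lemma}

\begin{proof}
Let $l_j^-$ and $l_j^+$ be the $L$-entries from $h_j$ to the wall labelled $c$, in $C_j$ and in $C_{j+1}$ respectively. By \eqref{eq:G},
\[
l_{j+1}^-=l_{j-1}^++\tau\frac{[1]}{[2]}\,(l_j^--l_j^+).
\]
We have $l_0^+=0$, $l_1^-=[2-x]/[2]$ and $l_1^+=[x]/[2]$. So $l_2^-=\tau[1-x]/[2]$, and Lemma~\ref{lem:series}(i) gives $x\le1$.

If $x<1$, then $l_2^+=\tau[1+x]/[2]$ by Lemma~\ref{lem:series}(ii). Hence $l_3^-=(1-\tau^2)[x]/[2]$. Its first coefficient is negative, which is impossible.
\end{proof}

\begin{lemma}\label{lem:z}
We have $z=1$ or $z=2$. Correspondingly, $\cos^2\theta_{bc}=\frac14$ or $\frac13$.
\end{lemma}

\begin{proof}
We know that $L_{bc}=[1]/[2]$ and $L_{cb}=[z]/[1+z]$. So the Gram matrix of $C$ is
\begin{equation}\label{eq:H}
G_{aa}=G_{bb}=1,\quad G_{ac}=0,\quad G_{ab}=-\tau\frac{[1]}{[2]},\quad
G_{bc}=-\frac{[1]}{[2]},\quad G_{cc}=\frac{[1][1+z]}{[2][z]} .
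\end{equation}
Letting $\kappa\to0$ gives $\theta_{ab}=\pi/5$ and $\cos^2\theta_{bc}=z/(2+2z)$. The Gram determinant of the unit normals is positive. So $z/(2+2z)<\sin^2(\pi/5)<3/8$, and $z<3$.

Cross the wall $c$, for which $L'_{cb}=[1]/[1+z]$. By \eqref{eq:G},
\[
G'_{aa}=1,\qquad G'_{ab}=G_{ab},\qquad G'_{bb}=1+\frac{[1][1-z]}{[2][z]}=G_{cc}.
\]
Hence $L'_{ba}=\tau[z]/[1+z]$. Now cross the wall $b$ of this new chamber. By Lemma~\ref{lem:series}(ii), $L''_{ba}=\tau[1]/[1+z]$, so
\[
G''_{aa}=1+\tau^2\frac{[1][1-z]}{[2][z]},\qquad G''_{ab}=-\tau\frac{[1]^2}{[2][z]} .
\]
Therefore
\[
L''_{ab}=\frac{\tau[1]}{[z+1]-\tau[z-1]}
=\frac{\tau q^z(1-q^2)}{1-\tau q^2+\tau q^{2z}-q^{2z+2}} .
\]
If $z$ is not an integer, the coefficient of $q^{3z}$ in this series is $-\tau^2<-2$. This contradicts Lemma~\ref{lem:series}(i).
\end{proof}

\begin{proposition}\label{prop:three}
In rank three, either all chambers are balanced with common $\sigma_a$, or $\mA$ is $H_3$ or $(H_4,A_1)$. In these two systems, every chamber at a vertex of multiplicity five has angles $\pi/2$, $\pi/5$, $\theta$, with $\cos^2\theta=\frac14$ and $\frac13$ respectively.
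\end{proposition}

\begin{proof}
If $C$ is balanced, apply Lemma~\ref{lem:balanced}. Otherwise its Gram matrix is \eqref{eq:H} with $z\in\{1,2\}$. The unit of length is fixed by $\sum w_j=3$. So by Lemma~\ref{lem:series}(iii) there are at most two such systems.

The systems $H_3$ and $(H_4,A_1)$ have rational weights. Each contains five coplanar lines at angles $\pi/5$. These have irrational cross-ratios, so neither arrangement is crystallographic. Hence they are the two systems, and $z=1$ gives $H_3$. In both, the icosahedral reflection group is transitive on the chambers at the vertices of multiplicity five.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

Rational weights are dense among the PK weights. So the two exceptional systems in Proposition~\ref{prop:three} are isolated. With Lemma~\ref{lem:balanced}, this proves Theorem~\ref{thm:cryst} for $d=3$ and arbitrary weights.

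\begin{proof}[Proof of Theorem~\ref{thm:three}]
The systems $H_3$ and $(H_4,A_1)$ are in the catalog. For any other system $\Delta_\mA$ is crystallographic. By Theorem~\ref{thm:CH} it is one of the $17$ arrangements of Theorem~\ref{thm:known}. It is not $A(31,1)$, because that arrangement contains the $H_3$ configuration, which has no realization over $\Q$. So $|\mA|\le19$, and Theorem~\ref{thm:known} shows that $\mA$ is in the catalog.
\end{proof}

\section{Arrangements of higher rank, Theorem~\ref{thm:cryst}}\label{sec:higher}

Let $d\ge4$. Call a plane \emph{pentagonal} if it contains exactly five vectors and consecutive lines make angles $\pi/5$. We apply Proposition~\ref{prop:three} to subsystems and restrictions, distinguishing whether such a plane exists.

\begin{lemma}\label{lem:nopent}
If $\mA$ has no pentagonal plane, then $\Delta_\mA$ is crystallographic.
\end{lemma}

\begin{proof}
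By Proposition~\ref{prop:three}, every chamber is balanced on each connected triple of labels, with $\sigma$ constant on the residue. Call an edge of a graph \emph{odd} if its tree has nodes of valence $4$. Call a cycle odd if it has an odd number of odd edges. Triangles are not odd. A chamber without odd cycles is balanced, so by Lemma~\ref{lem:balanced} it suffices to exclude odd cycles.

Take an odd cycle $I$ of least length among all chambers, occurring at $C$. It has length at least $4$ and no chord. Cross a wall $a\in I$, whose neighbours in $I$ are $b,c$. An edge of $I$ with no endpoint in $\{a,b,c\}$ keeps its plane. Any other edge of $I$ lies in a connected triple containing $a$; it persists by \eqref{eq:G} and keeps its parity. So $I$ is an odd cycle of the new chamber, and is chordless by minimality. By induction this holds throughout the $I$-residue.

For a chamber $D$ of the residue put $s_D=\sum_{a\in I}\rho_{D,a}$. By \eqref{eq:roots}, crossing the wall $a$ adds
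\[
\bigl(p_{ab}(1)+p_{ac}(1)-2\bigr)\rho_{D,a}
\]
to $s_D$, and the coefficient is non-negative. Fix $x\in C$ and follow a minimal gallery from $C$ to the opposite chamber $C^*$ of the residue. At each step $(\rho_{D,a},x)>0$, so $(s_{C^*},x)\ge(s_C,x)>0$. But every wall of $C^*$ with label in $I$ separates it from $C$. So $(s_{C^*},x)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:pent}
If $\mA$ has a pentagonal plane, then $\mA=H_4$.
\end{lemma}

\begin{proof}
Let the normals $u_1,u_2$ of a chamber $C$ span a pentagonal plane $\Pi$. By Proposition~\ref{prop:three}, a label joined to $\{1,2\}$ is joined to exactly one of them, with angle at most $\pi/3$.

There is only one such label. With two of them, the Gram matrix of the four normals would be entrywise at most that of a Coxeter diagram $[3,5,3]$ or $[5,3^{1,1}]$. These are not positive definite, and this is witnessed by a vector with non-negative entries. Name the labels so that $3$ is joined to $2$ and each set $\{1,\dots,j\}$ is connected.

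For $3\le j\le d$, restrict the subsystem spanned by $u_1,\dots,u_j$ to the intersection of the walls $4,\dots,j$. The result is irreducible of rank three. It has a chamber with normals $u_1,u_2,\bar u_3$, where $\bar u_3$ is the projection of $u_3$ orthogonal to $u_4,\dots,u_j$. The plane $\Pi$ is still pentagonal, because it is a direct summand of the subsystem with labels $1,2,4,\dots,j$. By Proposition~\ref{prop:three},
\[
c_j:=\cos^2\theta_{23}/|\bar u_3|^2\in\{\tfrac14,\tfrac13\}.
\]
Projecting orthogonally to one normal keeps the inner products of the others non-positive and their graph connected. So after $u_4,\dots,u_{j-1}$ have been removed in this way, the image of $u_j$ is not orthogonal to that of $u_3$. Hence $c_j$ is strictly increasing.

It follows that $d=4$, $c_3=\frac14$ and $c_4=c_3/\sin^2\theta_{34}=\frac13$. Thus $\theta_{23}=\theta_{34}=\pi/3$, and $C$ is a Coxeter chamber of type $H_4$.

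In each adjacent chamber the walls $1,2$ again give a pentagonal plane, and $3$ is joined to $2$. Across the walls $1,2,3$ this holds because the subsystem on these labels is $H_3$. Across the wall $4$ it follows from \eqref{eq:roots}, since $u_4\perp\Pi$. So adjacent chambers have the same labelled angles, and are mirror images of each other. Hence $\Delta_\mA$ is the Coxeter arrangement $H_4$. The weights agree on each equilateral triple plane, and these planes connect all the roots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cryst}]
The case $d=3$ was done in Section~\ref{sec:three}. For $d\ge4$, choose rational PK weights on $\Delta_\mA$ and apply Lemmas~\ref{lem:nopent} and~\ref{lem:pent}. If $\Delta_\mA$ is not crystallographic, every such choice gives $H_4$. By density, $\mA=H_4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
In rank three, the arrangements of the catalog are Coxeter arrangements or restrictions of them \cite{FV3}. In higher rank, use Theorems~\ref{thm:cryst} and~\ref{thm:CH}. Real PK arrangements are the arrangements of irreducible real $\vee$-systems \cite{BPV}, so the first claim follows.

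Coxeter arrangements are hereditarily free \cite{OT}. So are arrangements of rank at most two, and products of hereditarily free arrangements. This gives the second claim.
\end{proof}

\section{Weights in higher rank, Theorem~\ref{thm:higher}}\label{sec:weights}

We now allow arbitrary real weights. It remains to find all $\vee$-systems on restrictions of Weyl arrangements of rank $d\ge4$. Most of the exceptional ones turn out to be isolated, and the others are computed directly.

Fix covectors $\beta_j$ defining the arrangement, and write a system on it as $\{\sqrt{m_j}\,\beta_j\}$. We call the $m_j$ \emph{masses}. The system is isolated when its masses are unique up to a common factor. In a triple plane, the inner product determines the ratios of the three masses.

\subsection{Isolated systems}

\begin{lemma}\label{lem:isolated}
Let $\mA$ be irreducible of rank $d\ge4$. If its restrictions to three distinct hyperplanes of $\Delta_\mA$ are isolated, then $\mA$ is isolated.
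\end{lemma}

\begin{proof}
Take a second system on $\Delta_\mA$. The two canonical forms are proportional on each of the three hyperplanes. The factors agree, since the hyperplanes intersect non-trivially, and we scale them to $1$. A quadratic form vanishing on three hyperplanes is zero. So the canonical forms are equal.

Let $w'$ denote the second weights, and let $u_a^\perp$ be one of the three hyperplanes. The weights of the restriction to it are the $\nu_\Pi$ for multiple $\Pi\ni a$, and the $w_i$ for $i\sim a$. So these numbers agree for both systems. There are at least two multiple planes through $u_a$: otherwise \eqref{eq:group} gives $w_a=1$ or $\nu_\Pi=1$, and $\mA$ is reducible. Hence \eqref{eq:group} gives $w'_a=w_a$.

For a multiple plane $\Pi\ni a$ we now have
\[
\sum_{j\in\Pi,\,j\ne a}(w'_j-w_j)P_j=0 .
\]
If $\Pi$ has at most four vectors, this gives $w'=w$ on $\Pi$.

Otherwise place $\Pi$ in an irreducible subsystem of rank three. Among the non-isolated arrangements of Theorem~\ref{thm:known}, only $A(13,1)$ has a point of multiplicity above four. It consists of the sides and axes of a regular hexagon and the line at infinity. The point is the centre, and triple points connect all sides and axes. So whether or not the subsystem is isolated, $w'_j/w_j$ is constant on $\Pi$. The constant is $w'_a/w_a=1$.

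Every vector lies in a plane through $u_a$, so $w'=w$.
\end{proof}

Parabolic subgroups of $E_r$ of corank at least four are determined up to conjugacy by their type, except that $E_7$ has two classes of type $A_1^3$. One of them, denoted $(A_1^3)''$, gives the arrangement $F_4$, and so does $(E_8,D_4)$ \cite{FV1}.

\begin{lemma}\label{lem:E}
A system $(E_r,J)$ of rank at least four, with $J=\emptyset$ allowed, is isolated unless it is $(E_6,A_2)$, $(E_7,A_3)$, $(E_7,(A_1^3)'')$ or $(E_8,D_4)$.
\end{lemma}

\begin{proof}
The hyperplanes of $(E_r,J)$ correspond to the parabolic subgroups containing $J$ whose rank is larger by one. By Lemma~\ref{lem:isolated} we need three that give isolated systems. Inside a parabolic subgroup $A_{r-1}$, we describe $J$ by a partition of $r$, and enlarge it by merging two blocks.

In rank four we use the isolated systems of Theorem~\ref{thm:known}.
\begin{itemize}[leftmargin=*]
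\item In $E_8$, the types other than $D_4$ are given by the five partitions of $8$ into four parts. At least three of the six mergers avoid $(6,1,1)$. They give $A_1A_4$, $A_1^2A_3$, $A_2A_3$ or $A_1A_2^2$.
\item In $E_7$, work inside a parabolic subgroup $A_1A_2A_3$. Its factor $A_1A_2$ has six enlargements of type $A_1^2A_2$. The subgroup $A_1^3$ with one root in each factor has three. As $F_4$ is not isolated, this subgroup represents the class other than $(A_1^3)''$.
\item In $E_6$, work inside $A_1A_2^2$. The subgroup $A_1^2$ with a root in each of the first two factors has three enlargements of type $A_1^3$.
\end{itemize}

In rank at least five we use induction. Here $J$ is given by a partition of $r$ with at least five parts. For $r=8$ every merger gives an isolated system. For $r=6,7$ at least three parts equal $1$, and merging two of them gives an isolated system. Note for this that $(2,2,2,1)$ is isolated, since it has three mergers to $(3,2,2)$, of type $A_1^2A_2$.
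\end{proof}

\subsection{Proof of Theorem~\ref{thm:higher}}

\begin{proof}
By Theorems~\ref{thm:cryst} and~\ref{thm:CH} and Lemma~\ref{lem:E}, it remains to treat the classical restrictions and the arrangements $F_4$, $(E_7,A_3)$ and $(E_6,A_2)$. The last two are defined by the covectors in items (4) and (5). This is seen from the root subsystems $A_3^2A_1\subset E_7$ and $A_2^3\subset E_6$.

\emph{Type $A$.} The covectors are $e_i-e_j$, and disjoint pairs of indices give double planes. The resulting orthogonality relations say that $|e_i-e_j|^2=a_i+a_j$ for some numbers $a_i$. These are positive by Theorem~\ref{thm:BPV}(i). So the inner product is proportional to that of $\mathfrak A_d(c)$ with $c_i=1/a_i$. Triple planes connect all covectors, so the masses are proportional too.

\emph{Types $B$ and $D$.} The covectors are all the $e_i\pm e_j$ and some of the $e_i$. Since $d\ge4$, the double planes force the $e_i$ to be orthogonal. Write $|e_i|^2=1/c_i$. Up to a common factor, the triple planes give $e_i\pm e_j$ the mass $c_ic_j$. Let $m_i\ge0$ be the mass of $e_i$. The condition in the plane of $e_i,e_j$ is
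\[
(m_i+2c_ic_j)/c_i=(m_j+2c_ic_j)/c_j .
\]
Hence $m_i=2c_i(c_i+c_0)$ for some $c_0$, and we get $\mathfrak B_d(c)$.

\emph{The three remaining arrangements.} Suppose that the covectors forming double planes with $\beta$ span a hyperplane. Then this hyperplane is $\beta^\perp$ for every admissible inner product. So $\beta$ is an eigenvector of such an inner product relative to the Coxeter one, and non-orthogonal eigenvectors have equal eigenvalues.

In $F_4$ this applies to all roots, so the inner product is the Coxeter one up to scale. Triple planes connect the long roots, and also the short roots. This gives $F_4(t)$.

In $(E_7,A_3)$ it applies to the $e_i\pm e_j$. So up to scale, $e_1,e_2,e_3$ are orthonormal, $e_4$ is orthogonal to them, and $|e_4|^2=t$ for some $t>0$. In $(E_6,A_2)$ it applies to the $e_i-e_j$ and $f_i-f_j$. So the two planes are orthogonal and, up to scale, $|e_k|^2=1$ and $|f_l|^2=t$.

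Consider a triple plane $\{v+\beta,v-\beta,\beta\}$ with $v\perp\beta$. It satisfies the $\vee$-condition exactly when the masses are proportional to
\[
1,\qquad 1,\qquad 2|v|^2/|\beta|^2-2 .
\]
In $(E_7,A_3)$ take $\beta=e_k$, $e_i\pm e_j$ and $e_4$. In $(E_6,A_2)$ take $\beta=\frac12(e_i-e_j)$ and $\frac12(f_i-f_j)$. These planes connect all covectors and give the masses in items (4) and (5). Positivity of the masses gives the ranges of $t$.

\emph{Existence.} All the listed systems except $W_4(t)$ are known to be $\vee$-systems \cite{CV,FV1,FV2}. The configuration $W_4(t)$ has $27$ double planes and $26$ triple planes, which account for all $105$ pairs. The double planes pair $e_i-e_j$ with a difference of two $f$'s or with $e_k+f_l$, $k\ne i,j$, or arise from these by exchanging $e$ and $f$. All these pairs are orthogonal. Eighteen triple planes were treated above, and the other eight are equilateral with equal masses.

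So the operator $\sum\alpha\otimes\alpha$ commutes with every $P_j$, and is therefore scalar. The chosen inner product is thus proportional to the canonical one, and $W_4(t)$ is a $\vee$-system.
\end{proof}

\end{document}
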